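# Nuclear dimension is at most Hirsch length plus two for solvable groups of finite rank

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $h(G)$ denote Hirsch length, and let $\sigma$ be a circle-valued 2-cocycle on $G$.

**Previous results.** Eckhardt and Wu [EW], extending [EM, EGM], proved that $C^*(G,\sigma)$ has finite nuclear dimension for virtually polycyclic $G$. For $h=h(G)\ge1$ their bound is
$$\dim_{\rm nuc}C^*(G)\le f(h)=(h+1)!\,9^{(h+2)(h-1)/2}-1 .$$
In the twisted case it is $f(h+\operatorname{rank}H_2(G))$. They conjectured that a finitely generated elementary amenable group has finite Hirsch length exactly when its C\*-algebra has finite nuclear dimension. They verified this for some wreath products and for examples of P. Hall.

For finitely generated virtually abelian groups the dimension equals $h(G)$ [CLMW]; the twisted case is studied in [GKM]. The recent theorem [OA1] reduces finite nuclear dimension to at most one for algebras without elementary subquotients. It never applies directly to $C^*(G)$, which has a character.

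We replace the superexponential bound by one that is optimal up to an additive constant, and we enlarge the class of groups.

**Theorem A.** Suppose every finitely generated subgroup of $G$ is virtually solvable of finite Prüfer rank. Then for every $\sigma$,
$$\dim_{\rm nuc}C^*(G,\sigma)\le h(G)+2 .$$
In particular, this inequality holds for all virtually polycyclic groups and for all virtually torsion-free elementary amenable groups.

Since $\dim_{\rm nuc}C^*(\mathbb Z^h)=h$, only the constant 2 could be improved. For $h=3$ the general bound drops from $1{,}417{,}175$ to $5$.

**Theorem B.** Let $G$ be finitely generated and virtually nilpotent, and let $b$ be the largest first Betti number of a finite-index subgroup. Then
$$b\le\dim_{\rm nuc}C^*(G)\le b+2 .$$
The upper bound also holds for every $C^*(G,\sigma)$.

**Theorem C.** Suppose a countable group $G$ has a nilpotent normal subgroup $N$ of finite Hirsch length, with $G/N$ finitely generated and virtually nilpotent. Then $\dim_{\rm nuc}C^*(G,\sigma)<\infty$. This covers all finitely generated amenable linear groups of finite Hirsch length, over any field.

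Thus the implication "finite Hirsch length implies finite nuclear dimension" in the conjecture holds for virtually torsion-free groups and for linear groups. We do not settle it for arbitrary torsion, address its converse, or decide whether the 2 can be removed. The proofs use the 2026 preprints [OA1, OA2], through the statements (Q1)–(Q3) below.

**Method.** The general estimate for an extension adds the numbers of colours needed for the ideal and the quotient. We separate their approximations by a region carrying an approximately central copy of the Jiang–Su algebra $\mathcal Z$, so that they can use the same colours. All the separating regions in an induction can be merged, and together they cost two colours. Splitting an extension into three regions is an idea used in [BW, EFS]. Our work is to produce $\mathcal Z$ in the middle region and to prove an additive bound on the remaining part.

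## 2. Quoted results and covers

Write $A_\infty=\ell^\infty(A)/c_0(A)$. A map is *$n$-coloured* if it equals $\sum_{i=1}^n\varphi_i\psi_i$, where each $\psi_i$ is completely positive contractive (cpc) into a finite-dimensional algebra and each $\varphi_i$ is cpc order zero. Thus $\dim_{\rm nuc}A\le n$ means that $\mathrm{id}_A$ is a point-norm limit of $(n+1)$-coloured maps [WZ]. We freely use Choi–Effros lifting and the lifting of order zero maps with finite-dimensional domain.

- **(Q1)** [OA1] If $A$ is separable and nuclear, then $\dim_{\rm nuc}(A\otimes\mathcal Z)\le1$.
- **(Q2)** [OA1] A separable algebra of finite nuclear dimension with no nonzero elementary ideal subquotient is $\mathcal Z$-stable. The latter condition holds if no irreducible representation has a nonzero compact operator in its image.
- **(Q3)** [OA2] Every action of a countable amenable group $H$ on a simple, separable, unital, nuclear, stably finite, $\mathcal Z$-stable algebra $A$ absorbs the trivial action on $\mathcal Z$ up to cocycle conjugacy. Hence $\mathcal Z$ embeds unitally in $(A_\infty\cap A')^H$.
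- **(Q4)** [HRW] A separable $C_0(X)$-algebra with $X$ metrizable and finite-dimensional, and with $\mathcal Z$-stable fibres, is $\mathcal Z$-stable.
- **(Q5)** [EW] For virtually polycyclic $H$, $\dim_{\rm nuc}C^*(H,\sigma)$ is bounded in terms of $h(H)$. This follows from the bound in §1 and $\operatorname{rank}H_2(H)\le\binom{h(H)}2$.
- **(Q6)** [HW], [EW, Theorem 5.1] Let $\Gamma$ be finitely generated of polynomial growth degree $g$. For a twisted action on a $C(X)$-algebra $A$ compatible with an action on $X$,
$$\dim_{\rm nuc}(A\rtimes\Gamma)+1\le9^g(\dim X+1)\sup_{x,\ H\le\Gamma_x}\big(\dim_{\rm nuc}(A_x\rtimes H)+1\big).$$
- **(Q7)** [HW, §1.2], [EW, (5.1)] Let a finitely generated virtually nilpotent group $\Gamma$ act on a finite-dimensional compact metric space $X$. There is $m$ such that for every finite $L\subset\Gamma$ there is $\nu$ with the following property. For every $\delta>0$ there are an open cover $\mathcal U$ of multiplicity at most $m$ and locally constant maps $C_U:U\to X$, each taking at most $\nu$ values, such that:
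  - each set $Lx$ lies in some $U\in\mathcal U$;
  - $C_U(sx)=sC_U(x)$ whenever $s\in L$ and $x,sx\in U$;
  - $\operatorname{dist}(x,C_U(x))<\delta$ on $U$.

We also use an elementary fact.

**(†)** If a compact group acts continuously on a C\*-algebra $D$, then a compact set of group elements times a closed subset of $\operatorname{Prim}D$ is closed.

**Lemma 2.1.** In the setting of (Q7), let $L\ni1$ be finite and symmetric, and let $\varepsilon>0$. There is a finite symmetric set $\Omega\ni1$ such that, for every $\delta>0$, there are a finite partition of unity $(f_v)_{v\in I_1\sqcup\dots\sqcup I_m}$, open sets $U_v\supset\operatorname{supp}f_v$, points $y_v$, and locally constant maps $C_v:U_v\to\Omega y_v$ satisfying:

1. $f_vf_w=0$ for distinct $v,w$ in the same $I_i$;
2. $|f_v(sx)-f_v(x)|<\varepsilon$ for $s\in L$;
3. $C_v(sx)=sC_v(x)$ whenever $s\in L$ and $x,sx\in U_v$;
4. $\operatorname{dist}(x,C_v(x))<\delta$ on $U_v$.

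*Proof.* Apply (Q7) to $L^r$ with $r>2/\varepsilon$. Choose finitely many continuous $h_U:X\to[0,1]$, supported in $\{x:L^rx\subset U\}$, with $\max_Uh_U=1$. Put
$$g_U(x)=\max_{0\le j\le r,\ \gamma\in L^j}(1-j/r)h_U(\gamma x),\qquad f_{\mathcal S}=\Big(\min_{U\in\mathcal S}g_U-\max_{U\notin\mathcal S}g_U\Big)_+ .$$
The functions $f_{\mathcal S}$, for $\mathcal S\neq\emptyset$, sum to $1$ and satisfy (2). They vanish if $|\mathcal S|>m$, and those with equal $|\mathcal S|$ are orthogonal.

For each $\mathcal S$ choose $U\in\mathcal S$. Split $U$ and $f_{\mathcal S}$ according to the components of the graph on $C_U(U)$ with edges $y\sim sy$, $s\in L$. Equivariance of $C_U$ shows that (2) is preserved. Take $\Omega=L^\nu$. ∎

## 3. Core dimension

In this section $A$ is separable, unital and nuclear. The letter $E$ always denotes a finite subset of the unit ball of $\mathcal Z$.

For a finite set $F$, an *$(F,E,\varepsilon)$-buffer of size $p$* is a family of cpc maps $\theta_1,\dots,\theta_p$ on $\mathcal Z$ such that
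$$\theta_i(z)\theta_i(w)-\theta_i(1)\theta_i(zw),\qquad[\theta_i(z),\theta_l(w)]\ \ (i\ne l),\qquad[\theta_i(z),a]$$
have norm less than $\varepsilon$ for all $z,w\in E$ and $a\in F$.

**Definition.** We write $\operatorname{core}(A)\le n$ if there is $p$ with the following property. For all finite $F\subset A$, all $E$ and all $\varepsilon>0$, there are an $(n+1)$-coloured map $\Phi:A\to A$ and an $(F,E,\varepsilon)$-buffer of size $p$ in $A$ such that
$$\Big\|\Phi(a)+\sum_i\theta_i(1)a-a\Big\|<\varepsilon\qquad(a\in F).$$
We call $(\Phi,(\theta_i))$ *approximation data*.

By lifting, it suffices to find such data with values in $A_\infty$. It also suffices to take $F$ from a set with dense span. Core dimension does not increase under quotients or matrix amplification, and it takes the maximum on finite direct sums.

**Lemma 3.1.** Let $\theta_1,\dots,\theta_p$ be cpc order zero maps on $\mathcal Z$ with commuting ranges, and suppose $t=\sum\theta_i(1)\le1$. Then there is a cpc order zero map $\theta$ from $\mathcal Z$ into the algebra $D$ generated by these ranges, with $\theta(1)=t$.

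*Proof.* The central elements $\theta_i(1)$ make $D$ a $C_0([0,1]^p\setminus\{0\})$-algebra. Each nonzero fibre is generated by commuting unital copies of $\mathcal Z$, so it is isomorphic to $\mathcal Z$. By (Q4) there is a unital homomorphism $\iota:\mathcal Z\to M(D)$. Put $\theta=t\iota$. ∎

**Lemma 3.2.** One may take $p=1$ in the definition, and $\dim_{\rm nuc}A\le\operatorname{core}(A)+2$.

*Proof.* Let $F$ and $E$ increase with dense unions, and let $\varepsilon\to0$. The buffers give $p$ commuting order zero maps into $A_\infty\cap A'$. Lemma 3.1 replaces them by one map $\theta$ satisfying $(\Phi_j(a))_j+\theta(1)a=a$. Lifting $\theta$ proves the first claim.

The map $a\otimes z\mapsto a\theta(z)$ is cpc order zero on $A\otimes\mathcal Z$. By (Q1), $a\mapsto\theta(1)a$ is therefore a limit of 2-coloured maps into $A_\infty$. Lift these and add $\Phi_j$. ∎

**Cutoffs.** Let a countable amenable group act on a compact metric space $Y$, and let $\Delta$ be closed and invariant. A *cutoff for $\Delta$* is an asymptotically invariant sequence $e=(e_n)$ of positive contractions in $C_c(Y\setminus\Delta)$ that is eventually $1$ on each compact subset of $Y\setminus\Delta$. Its *transition sets* are $\overline{\{0<e_n<1\}}$. Følner averaging produces cutoffs whose transition sets lie in any prescribed sequence of neighbourhoods of $\Delta$.

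Fix a continuous partition of unity $\beta_0+\beta_1+\beta_2=1$ on $[0,1]$, with $\beta_0(0)=\beta_2(1)=1$ and with $\beta_0,\beta_2$ having disjoint supports.

Suppose $B$ is a twisted crossed product of a $C(Y)$-algebra, and let $I$ be the ideal generated by $C_0(Y\setminus\Delta)$. Then $e\in I_\infty\cap B'$ and $\|\beta_0(e)b\|\le\|b+I\|$ for $b\in B$. Consequently:

**(‡)** If approximation data for $B/I$ are lifted to maps $\Phi,\theta$ into $B$, then $\beta_0(e)\Phi$ and $\beta_0(e)\theta$ are approximation data for the map $b\mapsto\beta_0(e)b$. The number of colours and the tolerance are unchanged.

## 4. Nilpotent normal subgroups

### 4.1. Gluing invariant buffers

Let $A$ be a separable unital $C(X)$-algebra, with $X$ compact metric and finite-dimensional. Let a countable group $G$ act on $A$ by $\alpha$, preserving $C(X)$. Assume the action on $X$ factors through a finitely generated virtually nilpotent group, and let $m$ be as in (Q7).

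Suppose we are given invariant open sets $X_1\supset X_2\supset\cdots$ and invariant subsets $0\in\mathcal W_1\subset\mathcal W_2\subset\cdots\subset A$. Assume that $a\in\mathcal W_\kappa$ whenever every $a(x)$ has the form $tb(x)$, with $t\in[0,1]$ and $b\in\mathcal W_\kappa$ depending on $x$. These sets will record uniform bounds on complexity.

A unital cpc map $\theta:\mathcal Z\to A$, together with elements $\tilde\theta(z)\in\mathcal W_\kappa$ for $z\in E$, is *$(F,E,L,\varepsilon,\kappa)$-good on $V\subset X$* if
$$\theta(z)\theta(w)-\theta(zw),\quad[\theta(z),a],\quad\theta(z)-\tilde\theta(z),\quad\alpha_g\theta(z)-\theta(z)$$
have norm less than $\varepsilon$ in every fibre over $V$. Here $z,w\in E$, $a\in F$, and $g$ ranges over the elements of the finite set $L\subset G$ that have a fixed point in $V$. By upper semicontinuity of fibre norms, goodness on $\{x\}$ implies goodness on a neighbourhood of $x$.

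Consider the following hypothesis.

**(H)** For all $E,L,\varepsilon,\kappa$ there is $\kappa'$ such that, for every $x\in X_{\kappa'}$ and every $F\subset\mathcal W_\kappa$ with $|F|\le\kappa$, some map is $(F,E,L,\varepsilon,\kappa')$-good on $\{x\}$.

**Lemma 4.1.** Assume (H). For all $E,L,\varepsilon,\kappa$ there is $\kappa'$ with the following property. For every $F\subset\mathcal W_\kappa$ with $|F|\le\kappa$ and every compact $K\subset X_{\kappa'}$, there is an $(F,E,\varepsilon)$-buffer $\theta_1,\dots,\theta_m$ in $A$ such that:

- $\sum\theta_i(1)$ lies in $C(X)$ and equals $1$ on $K$;
- each $\theta_i(z)$, $z\in E$, is $\varepsilon$-invariant under $L$ and within $\varepsilon$ of $\mathcal W_{\kappa'}$.

*Proof.* We obtain the conclusions with $3\varepsilon$ in place of $\varepsilon$. Assume $L\ni1$ is symmetric. Take $\Omega$ from Lemma 2.1 and lift it to a finite symmetric subset of $G$. Put
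$$\kappa_0=|\Omega|\kappa+m|E||\Omega|^2(\dim X+1).$$
Let $\kappa_i\ge\kappa_{i-1}$ be given by (H) for $(E,\Omega L\Omega,\varepsilon,\kappa_{i-1})$, and set $\kappa'=\kappa_m$.

Let $K'\subset X_{\kappa'}$ be a compact neighbourhood of $\Omega K$. We construct finite closed covers $\mathcal V_1,\dots,\mathcal V_m$ of $K'$, with a map $\theta_V$ for each member $V$. Each cover will have multiplicity at most $\dim X+1$, and its relative interiors will cover $K'$.

Given the covers before step $i$, let $F_i(x)$ consist of the sets $\alpha_g(F)$, $g\in\Omega$, and the elements
$$\alpha_g\tilde\theta_V(z)\qquad(z\in E,\ g\in\Omega^2,\ V\in\mathcal V_l,\ l<i,\ x\in gV).$$
This is a subset of $\mathcal W_{\kappa_{i-1}}$ of size at most $\kappa_0$. Since the sets $V$ are closed, $F_i(x')\subset F_i(x)$ for $x'$ near $x$. By (H) and refinement, we can choose $\mathcal V_i$ so that each $\theta_V$ is $(F_i(x),E,\Omega L\Omega,\varepsilon,\kappa_i)$-good on $V$ for all $x\in V$.

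Now apply Lemma 2.1 with $\delta$ small, and keep only the $v$ for which $\operatorname{supp}f_v$ meets $K$. Write each value $p$ of $C_v$ as $g_py_v$ with $g_p\in\Omega$. For small enough $\delta$, each $v\in I_i$ admits $V(v)\in\mathcal V_i$ containing $y_v$ and all the sets $g_p^{-1}C_v^{-1}(p)$. Define
$$\theta_i(z)=\sum_{v\in I_i}\sum_pf_v\,1_{\{C_v=p\}}\,\alpha_{g_p}\theta_{V(v)}(z).$$

At most one summand is nonzero in each fibre. Translating by $g_p^{-1}$ gives the order zero and commutator estimates, by the choice of the sets $F_i$. Replacing $\theta_V$ by $\tilde\theta_V$ gives an approximant in $\mathcal W_{\kappa'}$.

For invariance, let $s\in L$. If the same $f_v$ is nonzero at $x$ and $sx$, put $p=C_v(x)$. Then $g_{sp}^{-1}sg_p\in\Omega L\Omega$ fixes $y_v\in V(v)$, so goodness applies. Otherwise the weights at both $x$ and $sx$ are less than $\varepsilon$. ∎

### 4.2. Invariant copies of $\mathcal Z$

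Let $N\trianglelefteq G$ be as in Theorem C, with upper central series $1=N_0\le\dots\le N_s=N$. The group $G$ acts on $C^*(N,\sigma)$ by $\alpha_g=\operatorname{Ad}u_g$.

For a nonzero quotient $A$ of $C^*(N,\sigma)$, let $A_i$ be the image of $C^*(N_i,\sigma)$. Say that $A$ has *level $i$* if $A_i$ has no nontrivial $N$-invariant ideal. Every $A$ has level $0$, and level $s$ means that $A$ is simple.

**Lemma 4.2.** Let $N\le H\le G$, and let $A$ be an $H$-equivariant quotient of level $i<s$. Then $A$ is an $H$-equivariant $C(X)$-algebra with $\dim X\le h(N)$ and with all fibres of level $i+1$.

*Proof.* Let $D$ be the quotient of $C^*(N_{i+1},\sigma)$ by the ideal generated by $\ker(C^*(N_i,\sigma)\to A_i)$. The compact dual $T$ of $N_{i+1}/N_i$ acts on $D$ with fixed algebra $A_i$. This action commutes with $N$, because $N_{i+1}/N_i$ is central in $N/N_i$. Hence $D$ has no nontrivial $(T\times N)$-invariant ideal.

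Let $Y\subset\operatorname{Prim}D$ be the hull of a maximal $N$-invariant ideal, and let $T_0$ be its stabilizer, a closed subgroup of $T$. By (†), $TY$ is closed, so it equals $\operatorname{Prim}D$. The translates of $Y$ are minimal closed $N$-invariant sets, so they partition $\operatorname{Prim}D$. The resulting map $\operatorname{Prim}D\to T/T_0$ is continuous, again by (†).

By Dauns–Hofmann, $D$ is a $C(T/T_0)$-algebra whose fibres have no nontrivial $N$-invariant ideals. Moreover $C(T/T_0)=D^N$, since $N$-fixed elements are central and are constant on minimal sets. This algebra is $H$-invariant. Its image $C(X)$ in $A$ is central, and $\dim X\le\dim T\le h(N)$. The image of $A_{i+1}$ in each fibre of $A$ is a nonzero equivariant quotient of a fibre of $D$, as required. ∎

The next result is an equivariant counterpart of work of Enstad and Vilalta [EV] on finitely generated nilpotent groups.

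**Proposition 4.3.** Let $N\le H\le G$. If an $H$-equivariant quotient $A\neq0$ of $C^*(N,\sigma)$ has no finite-dimensional representation, then $\mathcal Z$ embeds unitally in $(A_\infty\cap A')^H$.

*Proof.* Use downward induction on the level, for all $H$ at once.

At level $s$, the algebra $A$ is simple and infinite-dimensional. It has finite nuclear dimension by (Q5) and passage to inductive limits, so it is $\mathcal Z$-stable by (Q2). An $N$-invariant state exists by amenability and is a trace, so $A$ is stably finite. Now apply (Q3).

At lower levels, use Lemma 4.2. The induction hypothesis for the pairs $(A_x,H_x)$ gives (H), with $X_\kappa=X$ and $\mathcal W_\kappa=A$. Lemma 4.1 then gives $m$ commuting order zero maps into $(A_\infty\cap A')^H$ whose values at $1$ sum to $1$. Lemma 3.1 gives a unital order zero map, which is a homomorphism. ∎

**Proof of Theorem C.** We bound $\dim_{\rm nuc}(A\rtimes H/N)$ uniformly over the pairs $(A,H)$ of each level.

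At level $s$ there are two cases. If $A$ is a matrix algebra, the crossed product is a matrix algebra over a twisted group algebra of $H/N$, and (Q5) applies. Otherwise it is $\mathcal Z$-stable by Proposition 4.3, and (Q1) applies.

Lemma 4.2 and (Q6) pass a uniform bound from level $i+1$ to level $i$. Level $0$ includes $C^*(G,\sigma)$.

Finally, finitely generated amenable linear groups are nilpotent-by-(virtually abelian), by the theorems of Tits and Lie–Kolchin–Mal'cev. ∎

### 4.3. A uniform version

Call a group *minimax* if it has a finite subnormal series with finite, cyclic or quasicyclic factors. We use these standard facts [LR, Chapters 5 and 10]:

- Finitely generated virtually solvable groups of finite Prüfer rank are minimax.
- Minimax groups have finite Prüfer rank, and those of finite exponent are finite.
- The Fitting subgroup of a minimax group is nilpotent, with virtually abelian quotient.

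A *reduction* of $G$ is the quotient of a finite-index subgroup by an infinite normal subgroup. The main induction will use the following hypothesis.

**(R$_n$)** Every twisted group algebra of every reduction of $G$ has core dimension at most $n$.

For the rest of this section, $G$ is finitely generated and minimax, $N\trianglelefteq G$ is nilpotent, $G/N$ is virtually abelian, and $\sigma=1$ on $N\times N$. Put
$$M=Z(N)\cap[N,N],\qquad X=\widehat M,\qquad A=C^*(N).$$
We have $\alpha_g(u_n)=\chi_g(n)u_{gng^{-1}}$ for a character $\chi_g$ of $N$. Since $\chi_g$ is trivial on $M$, the group $G$ acts on $X$ by automorphisms. The sets $X[r]=\{x:x^r=1\}$ are therefore invariant. They are finite because $M/M^r$ is finite.

Let $X_\kappa=X\setminus X[\kappa!]$. Let $\mathcal W_\kappa$ consist of the $a\in A$ for which every $a(x)$ is a sum of at most $\kappa$ terms $cu_n(x)$, with $|c|\le1$ and $n\in N$.

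**Lemma 4.4.** These data satisfy (H).

*Proof.* Otherwise, for some $E,L,\varepsilon,\kappa$, there are counterexamples $x_j\in X_j$ and $F_j$ for each $\kappa'=j$. Fix a free ultrafilter $\omega$, and let $N^\omega\le G^\omega$ be the group ultrapowers. There is a natural representation
$$\pi:N^\omega\to U\Big(\prod\nolimits_\omega A_{x_j}\Big).$$
The subgroup $H\le G$ of elements fixing $x_j$ for $\omega$-almost all $j$ acts on this ultraproduct.

Fix $\zeta\in\mathbb T$ of infinite order. The group $x_j(M)$ has more than $j$ elements, so we can choose $\mu_j\in M$ with $x_j(\mu_j)\to\zeta$. In an $r$-generator nilpotent group, every element of the derived subgroup is a product of $r$ commutators [S, §1.2]. Since $N$ has finite Prüfer rank, $\mu=(\mu_j)$ is a finite product of commutators in $N^\omega$.

Choose a finite set $\Sigma\subset N^\omega$ containing the entries of these commutators and the at most $\kappa^2$ elements needed to express the sets $F_j(x_j)$. Put $G'=\langle G,\Sigma\rangle$ and $N'=G'\cap N^\omega$. Then $N'$ is nilpotent and $G'/N'=G/N$.

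*We claim that $h(N')<\infty$.* Let $\Lambda\le G/N$ be free abelian of finite index, and let $V_i$ be the lower central factors of $N$. The $\mathbb Z\Lambda$-module $V_1$ is finitely generated, so its torsion subgroup has finite exponent. It also has finite torsion-free rank. Its tensor powers have both of these properties, and they surject onto the $V_i$.

Hence, for each basis element $\lambda$ of $\Lambda$, some nonzero integer polynomial in $\lambda$ annihilates every $V_i$, and so every $V_i^\omega$. The group $N'_{\rm ab}$ has a finite filtration by subquotients of the $V_i^\omega$. A power of that polynomial therefore annihilates $N'_{\rm ab}$. Also, $N'_{\rm ab}$ is a finitely generated $\mathbb Z\Lambda$-module, because $G'$ is finitely generated and $G'/N'$ is finitely presented. Thus $N'_{\rm ab}\otimes\mathbb Q$ is finite-dimensional. Since $N'$ is nilpotent, the claim follows.

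The algebra $A'=C^*(\pi(N'))$ has no finite-dimensional representation. Indeed, $\pi(\mu)=\zeta1$ is a product of commutators of unitaries, and would have determinant $1$.

Apply Proposition 4.3 to $N'\trianglelefteq HN'$, with the ultralimit cocycle. We obtain a unital cpc map $\mathcal Z\to A'$ that, on $E$, is as nearly multiplicative, central and $(L\cap H)$-invariant as we wish. Approximate its values on $E$ by finite linear combinations from $\pi(N')$, and lift.

For $\omega$-almost all $j$ we have $L\cap G_{x_j}=L\cap H$. The lifts are therefore $(F_j,E,L,\varepsilon,\kappa')$-good on $\{x_j\}$ for $\omega$-almost all $j$, with $\kappa'$ independent of $j$. This is a contradiction once $j\ge\kappa'$. ∎

**Proposition 4.5.** If $M$ is infinite and (R$_n$) holds, then $B=C^*(G,\sigma)$ has core dimension at most $n$.

*Proof.* Fix $F=\{u_g:g\in L\}$, $E$ and $\varepsilon$. Let $\kappa_1$ be given by Lemma 4.1 for $(E,L,\varepsilon,1)$, and put $\Delta=X[\kappa_1!]$.

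The quotient of $B$ over $\Delta$ is a quotient of a twisted group algebra of the reduction $G/M^{\kappa_1!}$. Choose approximation data for it, with $n+1$ colours and a buffer of size one. Lift them to maps $\Phi,\theta$ into $B$.

Choose $L'\supset L$ and $\varepsilon'\le\varepsilon$ so that contractions which are $\varepsilon'$-invariant under $L'$ commute with $\theta(E)$ up to $\varepsilon$. Let $\kappa_2\ge\kappa_1$ be given by Lemma 4.1 for $(E,L',\varepsilon',\max(\kappa_1,m|E|))$.

Let $e=(e_j)$ be a cutoff for $\Delta$. Since $X[\kappa_2!]$ is finite, the transition sets eventually lie in $X_{\kappa_2}$. For each large $j$, make two choices.

1. Use the first application of Lemma 4.1 to choose a buffer $(\theta'_i)$ over $\operatorname{supp}e_j$. Its values on $E$ have at most $m|E|$ approximants in $\mathcal W_{\kappa_1}$.
2. Use the second application to choose a buffer $(\theta''_i)$ over the transition set, approximately commuting with those approximants.

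Regard these sequences as maps into $B_\infty$. The element $e$ commutes with $B$ and with $A_\infty$, and $\beta_0\beta_2=0$. Hence
$$\beta_0(e)\theta,\qquad\beta_1(e)\theta''_i,\qquad\beta_2(e)\theta'_i\qquad(1\le i\le m)$$
form an $(F,E,3\varepsilon)$-buffer of size $2m+1$. The values at $1$ of the last two families sum to $1-\beta_0(e)$. By (‡), this buffer and $\beta_0(e)\Phi$ are approximation data for $B$. ∎

## 5. Abelian normal subgroups

Throughout this section we assume:

- $N\trianglelefteq G$ is torsion-free abelian of finite rank $d$, and $\sigma=1$ on $N\times N$.
- $\Gamma=G/N$ has a normal subgroup $\Lambda\cong\mathbb Z^k$ of finite index.
- $\Lambda$ acts faithfully on $N$, and no eigenvalue of its elements on $N\otimes\mathbb C$ is a root of unity other than $1$.

Then $B=C^*(G,\sigma)$ is a twisted crossed product $C(X)\rtimes\Gamma$, where $\Gamma$ acts affinely on $X=\widehat N$. For a compact $\Gamma$-space $Y$ mapping equivariantly to $X$, write $B(Y)=C(Y)\rtimes\Gamma$, using the pulled-back twist.

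### 5.1. A buffer near the fixed sets

**Lemma 5.1.** Let $Y$ be such a space, metrizable and finite-dimensional. Let $\Delta\subset Y$ be closed and invariant, put $I=C_0(Y\setminus\Delta)\rtimes\Gamma$, and let $S\subset\Lambda$ be finite. Assume:

$(*)$ Each $y\in\Delta$ is fixed by some $\gamma\in S$ such that, for every $j\ge1$, all fixed points of $\gamma^j$ sufficiently near $y$ lie in $\Delta$.

Then there are a cutoff $e$ for $\Delta$ and cpc order zero maps $\vartheta_j:\mathcal Z\to I_\infty$, commuting with $e$, such that $\vartheta_j(1)=\beta_1(e)$ and $[\vartheta_j(z),b]\to0$ for all $z\in\mathcal Z$ and $b\in B(Y)$.

*Proof.* **Step 1: approximate eigenfunctions.** Fix $\zeta\in\mathbb T$ of infinite order. Apply Lemma 2.1 to $\Lambda\curvearrowright Y$, with the ball $L_n$ of radius $n$ and tolerance $1/n$, to obtain $\Omega_n$.

An element of $\Lambda$ that fixes a point fixes its whole $\Lambda$-orbit. So $(*)$ gives an open set $O_n\supset\Delta$ such that each $y\in O_n\setminus\Delta$ admits $\gamma\in S$ with
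$$\gamma^jy\ne y\quad(1\le j\le n),\qquad\operatorname{dist}(\gamma w,w)<1/n\quad(w\in\Omega_n^2y).$$
Choose a cutoff with transition sets $K_n\subset O_n\setminus\Delta$. Take the partition of Lemma 2.1 with $\delta$ small, keeping only the $v$ for which $\operatorname{supp}f_v$ meets $K_n$.

For each such $v$, the image of $C_v$ contains a point $y\in O_n\setminus\Delta$ and lies in $\Omega_n^2y$. The associated $\gamma$ has order greater than $n$ modulo $\Lambda_y$. Choose $\chi_v\in\widehat\Lambda$, trivial on $\Lambda_y$, with $|\chi_v(\gamma)-\zeta|\le2\pi/n$. Put
$$z_{i,n}(x)=\sum_{v\in I_i}f_v(x)\chi_v(\lambda),\qquad\text{where }C_v(x)=\lambda y .$$

Then $\sum_i|z_{i,n}|=1$ on $K_n$, and $|z_{i,n}|$ is $1/n$-invariant under $L_n$. If $|z_{i,n}(x)|\ge1/n$, then the corresponding $\chi_v$ and $\gamma$ satisfy
$$\operatorname{dist}(\gamma x,x)<2/n,\qquad|z_{i,n}(sx)-\chi_v(s)z_{i,n}(x)|<1/n\quad(s\in L_n).$$

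**Step 2: a recurrent model.** Let $C(\tilde Y)\subset C(Y)_\infty$ be generated by $C(Y)$, $e$, and the $\Gamma$-translates of $z_i=(z_{i,n})_n$ for $1\le i\le m$. Let $q:\tilde Y\to Y$ be the factor map.

Each character of $C(\tilde Y)$ is a limit of point evaluations in coordinates $n\to\infty$. By Step 1 and compactness of $\widehat\Lambda$, each $|z_i|$ is $\Lambda$-invariant, and $z_i(p)\ne0$ implies that there are $\chi\in\widehat\Lambda$ and $\gamma\in S$ with
$$z_i(\lambda p)=\chi(\lambda)z_i(p)\quad(\lambda\in\Lambda),\qquad\chi(\gamma)=\zeta,\qquad\gamma q(p)=q(p).$$

A point $p$ is therefore determined by $q(p)$, $e(p)$ and finitely many values $z_i(\lambda gp)$. Here $g$ runs over coset representatives for $\Lambda$, and $\lambda$ runs over $1$ and a basis. Thus $\tilde Y$ is finite-dimensional.

Suppose $0<e(p)<1$. Then some $z_i(p)$ is nonzero. The associated $\gamma$ fixes $q(p)$ and $e(p)$, and its powers rotate each remaining coordinate by the powers of a fixed scalar. One nonzero coordinate is rotated by the powers of $\zeta$. Hence **$p$ is a non-isolated point of its $\Lambda$-orbit**.

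**Step 3: $\mathcal Z$-stability.** The element $e$ is central in $B(\tilde Y)$. Let $J$ be the ideal generated by $e(1-e)$. It has finite nuclear dimension by (Q5) and (Q6).

Suppose an irreducible representation $\rho$ of $B(\tilde Y)$ with $\rho(e)\in(0,1)$ has a nonzero compact operator in its image. Put $R=C(\tilde Y)\rtimes\Lambda$, so that $B(\tilde Y)$ is a crossed product of $R$ by a finite group. By incomparability for such crossed products [LP], an ideal strictly containing a prime ideal has strictly larger intersection with $R$. So $\rho(R)$ contains a nonzero compact operator. Some irreducible subrepresentation $\rho'$ of $\rho|_R$ then has the same property.

Let $P=\ker\rho'$, and let $P'\supsetneq P$ be the preimage of the compact operators. Consider the dual action of $\widehat\Lambda$ on $R$.

If $\bigcap_\chi\chi(P')\subset P$, then (†) gives $\chi(P')\subset P$ for some $\chi$. It follows that $\chi^j(P')\subset P$ for all $j\ge1$. A sequence of these powers tends to $1$, so $P'\subset P$, which is false.

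Thus the invariant ideal $\bigcap_\chi\chi(P')$ is not contained in $P$. It is generated by its intersection with $C(\tilde Y)$, so $\rho'(f)$ is compact and nonzero for some $f\in C(\tilde Y)$. The support of $\rho'|_{C(\tilde Y)}$ therefore has an isolated point. This support is a $\Lambda$-invariant subset of $\{0<e<1\}$, contradicting Step 2.

By (Q2), $J\cong J\otimes\mathcal Z^{\otimes\infty}$. Let $\iota_j:\mathcal Z\to M(J)$ be the inclusion of the $j$th factor. Define $\vartheta_j$ as $\beta_1(e)\iota_j$ followed by the canonical map $J\to I_\infty$. ∎

For a finite conjugation-invariant set $S\subset\Lambda\setminus\{1\}$, let $\Delta(S)\subset X$ be the union of the fixed sets of its elements.

**Lemma 5.2.** The pair $(X,\Delta(S))$ satisfies $(*)$. If (R$_n$) holds, then $\operatorname{core}B(\Delta(S))\le n$.

*Proof.* Write $N$ additively, and let $\gamma\in\Lambda$. By the eigenvalue assumption, $1+\gamma+\dots+\gamma^{j-1}$ is injective on $(\gamma-1)N$. An injective endomorphism of a torsion-free abelian group of finite rank has finite cokernel. So $(\gamma^j-1)N$ has finite index in $(\gamma-1)N$. By duality, the fixed set $X^\gamma$ is open in $X^{\gamma^j}$. This proves $(*)$.

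For $\emptyset\ne T\subset S$, let $X^T$ be the common fixed set. Let $G_T\le G$ be the finite-index subgroup stabilizing $T$ under conjugation. The subgroup $N_T=\sum_{\gamma\in T}(\gamma-1)N$ is infinite and normal in $G_T$. Its elements are constant as functions on $X^T$. Hence $C(X^T)\rtimes(G_T/N)$ is a quotient of a twisted group algebra of the reduction $G_T/N_T$.

For $j\ge1$, put $Y_j=\bigsqcup_{|T|=j}X^T$. The algebra $B(Y_j)$ is a finite direct sum of matrix algebras over the algebras just described. So $\operatorname{core}B(Y_j)\le n$.

Let $\Delta_j$ be the set of points fixed by at least $j$ elements of $S$. The surjection $Y_j\to\Delta_j$ is a homeomorphism over $\Delta_j\setminus\Delta_{j+1}$. Thus $B(\Delta_j)\subset B(Y_j)$, and
$$I=C_0(\Delta_j\setminus\Delta_{j+1})\rtimes\Gamma$$
is an ideal in both. The preimage of $\Delta_{j+1}$ in $Y_j$ satisfies $(*)$: at a point $x$ of the piece $X^T$, use any $\gamma\in S\setminus T$ fixing $x$. Let $e$ and $\vartheta_l$ be given by Lemma 5.1.

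We now use downward induction on $j$, starting from $\Delta_{|S|+1}=\emptyset$. Take lifted approximation data $(\Phi,\theta)$ for $B(\Delta_{j+1})$ and approximation data $(\Phi',\theta')$ for $B(Y_j)$. The map
$$\beta_0(e)\Phi+\beta_2(e)\Phi'$$
takes values in $B(\Delta_j)_\infty$. It is $(n+1)$-coloured, because its two parts are orthogonal. For large $l$, the three maps $\beta_0(e)\theta$, $\vartheta_l$ and $\beta_2(e)\theta'$ complete it to approximation data for $B(\Delta_j)$. Since $\Delta_1=\Delta(S)$, the lemma follows. ∎

### 5.2. An additive bound away from the fixed sets

Fix a word length on $\Gamma$, and let $\Gamma(R)$ be the ball of radius $R$. An *$R$-chain* in a subset $V$ of a $\Gamma$-set is a sequence of points $\gamma_0x,\dots,\gamma_lx\in V$, with labels satisfying $\gamma_0=1$ and $|\gamma_i\gamma_{i-1}^{-1}|\le R$. Call $V$ *$(R,D)$-bounded* if every such chain has $|\gamma_l|\le D$.

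If $V$ is $(R,D)$-bounded and $V'$ is $(D+2R,D')$-bounded, then
$$V\cup V'\ \text{ is }\ (R,D'+2D+2R)\text{-bounded}.\tag{1}$$
Indeed, the successive visits of an $R$-chain to $V'$ form a $(D+2R)$-chain. The next proof uses this standard union argument from asymptotic dimension theory; compare [CJMST].

**Lemma 5.3.** For every $R$ there are $D$ and a finite conjugation-invariant $S\subset\Lambda\setminus\{1\}$ such that every compact $K\subset X\setminus\Delta(S)$ is covered by $k+1$ open $(R,D)$-bounded sets.

*Proof.* For finite $H\le\Gamma$, the space $\Gamma/H$ has asymptotic dimension $k$, since quotienting a proper metric space by a finite isometry group preserves asymptotic dimension [K]. So $\Gamma/H$ is covered by $k+1$ sets in which $r$-chains visit boundedly many points. The labels of these chains take boundedly many values, and hence have bounded length. There are finitely many conjugacy classes of finite subgroups, so these sets are $(r,D(r))$-bounded with $D(r)$ independent of $H$.

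Put $R_1=R$ and $D_1=D(R)$, and define
$$R_{i+1}=D_i+2R,\qquad D_{i+1}=D(R_{i+1})+2D_i+2R .$$
Apply Lemma 2.1 with $L=\Gamma(\max_{i\le m}R_i)$ and $\varepsilon=1/(2m)$ to obtain $\Omega$. Choose $S$ to meet each infinite subgroup generated by a subset of $\Omega L\Omega$.

Given $K$, take $\delta<\operatorname{dist}(K,\Delta(S))$. The sets $V_v=\{f_v>1/(2m)\}$ cover $X$; keep those meeting $K$. For these, $y_v\notin\Delta(S)$, so the group $H_v=\langle\Omega L\Omega\cap\Gamma_{y_v}\rangle$ is finite.

When $C_v(x)=\gamma y_v$ with $\gamma\in\Omega$, send $x$ to $\gamma H_v$. This is a well-defined, locally constant, $L$-equivariant map $V_v\to\Gamma/H_v$. For $v\in I_i$, pull back the cover at scale $R_i$.

By (1) and (2) of Lemma 2.1, an $R_i$-chain in $\bigcup_{v\in I_i}V_v$ stays in one $V_v$. So this union is covered by $k+1$ open $(R_i,D(R_i))$-bounded sets. Merge the $m$ covers successively using the union estimate (1), and take $D=D_m$. ∎

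The usual groupoid estimate [GWY, BL] would give $(d+1)(k+1)$ colours in the next lemma. We make the pieces share colours.

**Lemma 5.4.** Let $W_0,\dots,W_k\subset X$ be open and $(R,D)$-bounded, and let $q_a\in C_c(W_a)$ be positive contractions. Let $F$ be a finite set of unitaries $u_g$ with $|gN|\le R$. Then the map
$$b\mapsto\sum_{a=0}^kq_abq_a$$
can be approximated arbitrarily well on $F$ by $(d+k+1)$-coloured maps. Their order zero parts can be taken in the hereditary subalgebra generated by $C_0(\bigcup W_a)$.

*Proof.* Fix $\varepsilon>0$, and put $K_a=\operatorname{supp}q_a$.

**Step 1: walls.** Let $C\le\mathbb T$ be the countable group generated by the roots of unity and the values of $\sigma$. For $\xi\in\mathbb T$, the *wall*
$$\{x\in X:x(n)\in\xi C\text{ for some }n\in N\}$$
is $\Gamma$-invariant. The space $X$ has a base of open sets with boundary in this wall.

Choose $d+k+1$ values of $\xi$ that are multiplicatively independent modulo $C$. Call their walls $\Theta_0,\dots,\Theta_k$ and $\Theta'_1,\dots,\Theta'_d$. Any $d+1$ elements of $N$ satisfy a nontrivial relation, so **no point lies on $d+1$ of these walls**.

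Put $\Theta_{a,0}=\Theta_a$ and $\Theta_{a,j}=\Theta'_j$ for $j\ge1$. Choose open sets
$$W_a\supset W_{a,0}\supset\dots\supset W_{a,d}\supset K_a,\qquad\partial W_{a,j}\subset\Theta_{a,j}.$$
Let $\mathcal G_{a,j}\subset\Gamma\ltimes X$ be the open subgroupoid generated by the steps of length at most $R$ within $W_{a,j}$. These groupoids decrease with $j$.

**Step 2: one colour off each wall.** Fix $(a,j)$, and write $\mathcal G=\mathcal G_{a,j}$. Let $\mathcal G_x\subset\Gamma(D)$ be the set of labels of arrows starting at $x$.

If $x\in K_a\setminus\Theta_{a,j}$, its orbit misses $\partial W_{a,j}$, so $\mathcal G_{x'}=\mathcal G_x$ for $x'$ near $x$. Let $H=\mathcal G_x\cap\Gamma_x$, a finite group. Choose representatives $\gamma_1,\dots,\gamma_r$ for $\mathcal G_x/H$, with implementing unitaries $w_1,\dots,w_r$. Take a small $H$-invariant open set $U\ni x$, with boundary in $\Theta_{a,j}$, on which $\mathcal G_{x'}$ is constant and whose translates $\gamma_iU$ are disjoint. Call $\bigsqcup\gamma_iU$ a *chart*.

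There are a homomorphism and a unital cpc map
$$\Psi:M_r(C_0(U)\rtimes H)\to B,\qquad(b_{il})\mapsto\sum w_ib_{il}w_l^*,$$
$$B\to M_r(C(X)\rtimes H),\qquad b\mapsto\hat b=\big(\mathbb E_H(w_i^*bw_l)\big)_{il},$$
where $\mathbb E_H$ is the canonical expectation. Let $\psi(b)$ be the evaluation of $\widehat{q_abq_a}$ at $x$. It lies in a finite-dimensional algebra $D_x$.

By semiprojectivity, after shrinking $U$, evaluation at $x$ has a homomorphic section $\pi:D_x\to M_r(C(\overline U)\rtimes H)$. Shrinking again, $\pi\psi(b)$ is within $\varepsilon$ of $\widehat{q_abq_a}|_{\overline U}$ for $b\in F$.

For $b\in F$, the element $q_abq_a$ is supported on $\mathcal G$. So if $t$ is a $\mathcal G$-invariant positive contraction compactly supported in the chart, then $tq_abq_a=\Psi(t|_U\,\widehat{q_abq_a})$. Hence $\varphi=\Psi(t|_U\,\pi(\cdot))$ is cpc order zero, and
$$\|\varphi\psi(b)-tq_abq_a\|\le\varepsilon\qquad(b\in F).\tag{2}$$

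Cover $K_a\setminus\Theta_{a,j}$ by a sequence of charts, and remove from each the closures of its predecessors. This gives disjoint invariant open sets whose union $O_{a,j}$ still contains $K_a\setminus\Theta_{a,j}$. By orthogonal sums, a one-coloured approximation (2) exists for every invariant positive contraction $t\in C_c(O_{a,j})$.

For compact $A\subset O_{a,j}$, there is such a $t$ equal to $1$ on $A$ and supported in any given neighbourhood of $\Gamma(D)A$. To obtain it, take the maximum of a bump function over $\mathcal G$-orbits, using that $\mathcal G_x$ is locally constant on $O_{a,j}$.

**Step 3: sharing colours.** The compact set $C_{a,j}=K_a\setminus O_{a,j}$ lies in $\Theta_{a,j}$. For $\eta\ge0$, start with $K_a^0=K_a$ and define, for $0\le j\le d$,
$$P_{a,0}=C_{a,0},\qquad P_{a,j}=C_{a,j}\cup\bigcup_{a'<a}\Gamma(2D)K_{a'}^j\quad(j\ge1),$$
$$K_a^{j+1}=\{x\in K_a^j:\operatorname{dist}(x,P_{a,j})\le\eta\}.$$

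First take $\eta=0$. We claim that, for $j\ge1$, each point of $K_a^j$ lies on $\Theta_a$ and on at least $j$ of the walls
$$\Theta_0,\dots,\Theta_a,\ \Theta'_1,\dots,\Theta'_{j-1}.$$
This is clear for $j=1$. Let $x\in K_a^{j+1}$. If $x\in C_{a,j}$, it lies on the additional wall $\Theta'_j$. Otherwise $x$ is a translate of a point of $K_{a'}^j$ with $a'<a$. By invariance it lies on $j$ of the walls listed for $(a',j)$, and it also lies on $\Theta_a$. This proves the claim.

It follows that $K_a^{d+1}=\emptyset$ for $\eta=0$. As $\eta\downarrow0$, the compact sets $K_a^j$ decrease to their values at $\eta=0$. So we can fix $\eta>0$ for which every $K_a^{d+1}$ is empty.

The compact sets
$$A_{a,j}=\{x\in K_a^j:\operatorname{dist}(x,P_{a,j})\ge\eta\}\qquad(0\le j\le d)$$
now cover $K_a$. For fixed $j\ge1$, the sets $\Gamma(D)A_{a,j}$ are pairwise disjoint. Choose invariant functions $t_{a,j}$ as in Step 2, equal to $1$ on $A_{a,j}$, with disjoint supports for each fixed $j\ge1$. Put
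$$t'_{a,j}=t_{a,j}\prod_{i<j}(1-t_{a,i}).$$
This function is $\mathcal G_{a,j}$-invariant because the groupoids decrease, and $\sum_jt'_{a,j}=1$ on $K_a$.

Apply (2) to each $t'_{a,j}$. The terms with $j=0$ use $k+1$ colours. For each $j=1,\dots,d$, the terms are orthogonal and share one colour. The total error is at most $(d+k+1)\varepsilon$. ∎

**Proposition 5.5.** If (R$_{d+k}$) holds, then $\operatorname{core}B\le d+k$.

*Proof.* Fix a finite set $F$ of unitaries $u_g$ with $|gN|\le R$, and fix $E$ and $\varepsilon$. Choose $r$ so that $(k+1)\sqrt{(k+1)R/r}<\varepsilon$. Take $S$ from Lemma 5.3 at scale $R+2r$.

By Lemmas 5.1 and 5.2, we have a cutoff $e$ for $\Delta(S)$, maps $\vartheta_l$, and lifted approximation data $(\Phi,\theta)$ for $B(\Delta(S))$ with $d+k+1$ colours.

For each $n$, cover $K=\operatorname{supp}\beta_2(e_n)$ by sets $V_0,\dots,V_k$ from Lemma 5.3. Choose positive contractions $h_a\in C_c(V_a)$ with $\max_a h_a=1$ on $K$. Put
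$$g_a(x)=\max_{|\gamma|\le r}(1-|\gamma|/r)h_a(\gamma x),\qquad p_a=g_a\prod_{a'<a}(1-g_{a'}),\qquad q_a=(p_a\beta_2(e_n))^{1/2}.$$
The functions $p_a$ sum to $1$ on $K$, and vary by at most $(k+1)R/r$ under $\Gamma(R)$. Hence
$$\Big\|\sum_aq_abq_a-\beta_2(e_n)^{1/2}\,b\,\beta_2(e_n)^{1/2}\Big\|<\varepsilon\qquad(b\in F).$$

The open sets $W_a=\Gamma(r)V_a\setminus\operatorname{supp}\beta_0(e_n)$ are $(R,D+2r)$-bounded and contain $\operatorname{supp}q_a$. So for large $n$, Lemma 5.4 approximates $b\mapsto\beta_2(e_n)b$ within $2\varepsilon$ on $F$. It uses $d+k+1$ order zero maps, all orthogonal to $\beta_0(e_n)$.

Lift the order zero parts of $\beta_0(e)\Phi$ into the hereditary subalgebras generated by the $\beta_0(e_n)$. By orthogonality, the sum of the two approximations is still $(d+k+1)$-coloured. For large $l$ and then large $n$, lifts of $\beta_0(e)\theta$ and $\vartheta_l$ supply the required buffer, of size two. ∎

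## 6. Proofs of Theorems A and B

For a finitely generated minimax group $G$, let $a(G)$ be the maximum of $h(Q)$ over the quotients $Q$ of finite-index subgroups of $G$ for which $\operatorname{Fitt}(Q)$ is virtually abelian. Then $a(G)\le h(G)$, and $a$ does not increase under reductions.

**Theorem 6.1.** For such $G$ and every $\sigma$, we have $\operatorname{core}C^*(G,\sigma)\le a(G)$. Consequently
$$\dim_{\rm nuc}C^*(G,\sigma)\le a(G)+2 .$$

*Proof.* Induct on the number of infinite factors in a minimax series. Finite groups have core dimension zero. Every reduction has fewer infinite factors, so we may assume (R$_{a(G)}$).

Start with $N=\operatorname{Fitt}(G)$. If $C^*(N,\sigma)$ has no finite-dimensional representation, Proposition 4.3 gives approximation data with $\Phi=0$.

Otherwise, take a finite-dimensional $\sigma$-representation of $N$. Together with the scalars, its image is a nilpotent subgroup of a unitary group. The identity component of its closure is a torus. So a finite-index subgroup of $N$ has a common eigenvector, and $\sigma$ is a coboundary on that subgroup.

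Replace $N$ by the subgroup generated by suitable powers, which is characteristic and of finite index. After changing $\sigma$ by a coboundary, we have $\sigma=1$ on $N\times N$. The group $G/N$ is still virtually abelian.

*Case 1: $[N,N]$ is infinite.* We show that $M=Z(N)\cap[N,N]$ is infinite. If $M$ had finite exponent $r$, then each factor of the series $[N,N]\cap Z_i(N)$ would have exponent dividing $r$. This follows inductively from
$$[x^r,g]\equiv[x,g]^r\pmod{Z_{i-1}(N)}\qquad(x\in Z_{i+1}(N),\ g\in N).$$
The minimax group $[N,N]$ would then be finite. So $M$ is infinite, and Proposition 4.5 applies.

*Case 2: $[N,N]$ is finite.* Then $N/Z(N)$ has finite exponent, so it is finite. Replace $N$ by $Z(N)$. This is a finitely generated module over the Noetherian ring $\mathbb Z[G/N]$, so its torsion subgroup has finite exponent. Passing to a power, we may assume $N$ is torsion-free abelian and of finite index in $\operatorname{Fitt}(G)$. In particular $a(G)=h(G)$.

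Choose a free abelian normal subgroup $\Lambda$ of finite index in $G/N$. Its eigenvalues on $N\otimes\mathbb C$ generate a finitely generated subgroup of $\mathbb C^\times$. Replacing $\Lambda$ by a power makes this subgroup torsion-free.

The kernel of $\Lambda\to\operatorname{Aut}N$ has a nilpotent normal preimage in $G$. That preimage lies in $\operatorname{Fitt}(G)$, so the kernel is finite, hence trivial. The assumptions of §5 now hold with $d+k=h(G)=a(G)$, and Proposition 5.5 applies.

The nuclear dimension bound follows from Lemma 3.2. ∎

**Proof of Theorem A.** Each finitely generated $H\le G$ is minimax, with $a(H)\le h(H)\le h(G)$. The algebra $C^*(G,\sigma)$ is the inductive limit of the algebras $C^*(H,\sigma)$. The bound of Theorem 6.1 passes to this limit [WZ].

For the last assertion, a virtually torsion-free elementary amenable group of finite Hirsch length is virtually solvable of finite Prüfer rank, by [HL] and [LR, §5.2]. If the Hirsch length is infinite, there is nothing to prove. ∎

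**Proof of Theorem B.** A virtually nilpotent group with virtually abelian Fitting subgroup is virtually abelian. Hence $a(G)=b$, and Theorem 6.1 gives the upper bound.

For the lower bound, choose a finite-index normal subgroup $G_0$ with first Betti number $b$. Then $G/[G_0,G_0]$ is virtually abelian of Hirsch length $b$. Its C\*-algebra is a quotient of $C^*(G)$ and has nuclear dimension $b$ by [CLMW]. ∎
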